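# From Leave-One-Out Errors to the Sharp Sample Complexity of PAC Learning: Peeling is Optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider realizable PAC learning, where a learner receives independent examples labeled by an unknown member of a class of VC dimension $d$ and must reach error at most $\varepsilon$ with probability at least $1-\delta$. The number of examples required has been known only up to a constant factor. We determine its worst case over classes to first order. For $\delta\le1/2$, as $\varepsilon\to0$ and $d+\log(1/\delta)\to\infty$, it equals $(1+o(1))\rho/\varepsilon$, where $\rho>d$ solves
$$\rho-d-d\log(\rho/d)=\log(1/\delta).$$
The best possible guarantee is thus a worst case over a relative entropy ball centered at the leave-one-out error. It is attained by a learner that reorders the sample so that the one-inclusion graph rule makes no mistakes on a final segment. The upper bound is non-asymptotic. It extends to multiclass problems, to continuous instance spaces and to stochastic programs with bounded costs.

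**Keywords:** PAC Learning, Sample Complexity, Large Deviations, Relative Entropy, One-Inclusion Graph, Distributionally Robust Optimization

## 1. Introduction

We consider classification problems in which the labeling function belongs to a known class of VC dimension $d$, while the distribution of the instances is arbitrary and unknown. A basic question in the model of Valiant (1984) is how many examples are needed to guarantee error at most $\varepsilon$ with probability at least $1-\delta$. The order of magnitude is $(d+\log(1/\delta))/\varepsilon$. In this paper we find the leading constant, which turns out to depend on the ratio of $\log(1/\delta)$ to $d$.

The order of magnitude took three decades to establish. Blumer et al. (1989) and Ehrenfeucht et al. (1989) proved lower bounds of about $\log(1/\delta)/\varepsilon$ and $(d-1)/(32\varepsilon)$, respectively. Hanneke (2016), building on Simon (2015), matched their order. Bagging (Larsen 2023) and a majority of three consistent classifiers (Rawal and Zhivotovskiy 2026) also have the optimal order. Hanneke and Larsen both asked whether their large constants could be reduced. The best guarantee known to us is
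$$n\ \ge\ 9.64\,\frac{d+\log(2/\delta)}{\varepsilon},\tag{1}$$
due to Aden-Ali et al. (2023b) and extended to multiclass problems in terms of the DS dimension by Pabbaraju (2026). For the *expected* error the sharp answer $(1+o(1))d/n$ has long been known (Haussler et al. 1994, Li et al. 2001).

Our results parallel those of Van Parys, Mohajerin Esfahani and Kuhn (2017). They optimize over all data-driven procedures whose *out-of-sample disappointment*, the probability that the true cost exceeds the promised cost, is exponentially small under every model. They show that the best promise is a worst case over a relative entropy ball with the observed distribution in the first argument, and they rule out all improvements by a change of measure. Their finite sample bound counts empirical distributions, which costs a factor exponential in the number of scenarios. It therefore does not address PAC learning. We show that their principle does govern PAC learning once the ball is centered at the leave-one-out error instead of the training error.

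Write $L=\log(1/\delta)$, and let $\rho(d,L)$ be the largest $b$ for which the relative entropy of $\mathrm{Poi}(d)$ with respect to $\mathrm{Poi}(b)$ is at most $L$. We prove the following.

- Every class of VC dimension $d$ on a countable space can be learned from $\lceil\rho(d,\log(2/\delta))/\varepsilon\rceil$ examples. In particular, it suffices that
$$n\ \ge\ \frac{d+\sqrt{2d\log(2/\delta)}+\log(2/\delta)}{\varepsilon}.$$
This improves (1) by a factor of more than $5.6$ for all $d$, $\varepsilon$ and $\delta$.
- The bound is optimal up to a factor $1+o(1)$ as $\varepsilon\to0$ and $d+L\to\infty$ with $\delta\le1/2$, whatever the relative growth of the three parameters.
- The same first-order formula holds for measurable classifiers on separable metric spaces. On countable spaces it also holds for multiclass and partial classes.
- For any stochastic program with costs in $[0,1]$ and average leave-one-out cost at most $d/j$ on samples of size $j$, the predictor of Van Parys et al. centered at $d/n$ with radius $r$ can be met with disappointment at most $e^{-rn}$. This exponent cannot be improved.

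The closest earlier method is that of Aden-Ali et al. (2023b), which builds on the online-to-batch conversion of Littlestone (1989). They train a leave-one-out rule on prefixes of the sample, bound its mistakes by one concentration inequality, bound its risk by another, and take a majority vote. Each step loses a constant. We keep the prefixes and replace the rest. We reorder the sample so that no mistakes occur, at the price of an explicit likelihood ratio. Instead of voting, we assign each instance its own random prefix.

Some limits should be stated. The learner with the sharp constant is randomized and improper, as the definition in Hanneke (2016) allows. Our deterministic learner loses a factor of two. The lower bound concerns the hardest class of each dimension, and some classes are easier. If $d$ and $\delta$ both stay fixed, Theorem 5 confines the constant to an interval but does not identify it.

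Section 2 formulates the problem and Section 3 develops the large deviation tools. Section 4 constructs the learner and proves its optimality. Section 5 treats continuous spaces and general costs.

**Notation.** Logarithms are natural, and $d\ge1$ is an integer. We write $\mathrm{Poi}(t)$ and $\mathrm{Bin}(n,p)$ for Poisson and binomial variables. The variables $W_1,W_2,\dots$ are independent and exponential with mean one.

## 2. Data-driven classification

### 2.1. Learners and leave-one-out rules

Let $\mathcal H$ be a class of functions from an instance space $\mathcal X$ to $\{0,1\}$. Until Section 5, $\mathcal X$ is countable. An *example* is a pair $z=(x,y)$, and a classifier $h$ *mislabels* it if $h(x)\ne y$. A finite set of examples is *realizable* if some $f\in\mathcal H$ labels all of them correctly.

A *model* $\mathbb P$ is the law of $(x,f(x))$, where $f\in\mathcal H$ and $x$ has any distribution. The *risk* of $h$ is $c(h,\mathbb P)=\mathbb P(h(x)\neq y)$. A *learner* maps $n$ independent examples and an independent random seed to a classifier $\hat h:\mathcal X\to\{0,1\}$.

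**Definition 1 (Leave-one-out rule).** A leave-one-out rule of order $d$ assigns a classifier $B(S)$ to each realizable set $S$ in such a way that every realizable set $U$ satisfies
$$\big|\{z\in U:\ B(U\setminus\{z\})\text{ mislabels }z\}\big|\le d.$$

**Theorem 1 (Haussler et al. 1994).** *Every class of VC dimension at most $d$ has a leave-one-out rule of order $d$.*

The rule in question is the one-inclusion graph rule. Our upper bounds use nothing else about $\mathcal H$.

### 2.2. Optimizing over all learners

**Definition 2 (Disappointment and sample complexity).** For $\varepsilon,\delta\in(0,1)$, the disappointment of a learner under $\mathbb P$ is $\Pr(c(\hat h,\mathbb P)>\varepsilon)$. The sample complexity of $\mathcal H$ is the value of
$$\begin{array}{ll}\text{minimize}& n\quad\text{over all } n\text{ and all learners using }n\text{ examples}\\ \text{subject to}&\Pr\big(c(\hat h,\mathbb P)>\varepsilon\big)\le\delta\quad\text{for every model }\mathbb P.\end{array}\tag{2}$$
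We denote by $M(d,\varepsilon,\delta)$ its supremum over all classes of VC dimension at most $d$.

If $n$ is feasible in (2), so is every larger sample size, because examples can be ignored.

**Example 1 (Large disappointment).** A leave-one-out rule of order $d$ yields expected risk at most $d/(n+1)$, but its disappointment need not decay exponentially. Aden-Ali et al. (2023a) construct one-inclusion graph rules for which Markov's inequality is essentially tight.

**Example 2 (Scenario programs).** Under suitable uniqueness assumptions, the solution of a convex program with $d$ variables and $n$ sampled constraints has violation probability above $\varepsilon$ with probability at most $\Pr(\mathrm{Bin}(n,\varepsilon)<d)$ (Campi and Garatti 2008). Bounds of this kind rely on the solution being stably determined by $d$ samples; see also Bousquet et al. (2020). We will attain the same exponent, for small $\varepsilon$, without any such structure.

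## 3. Large deviation inequalities

**Definition 3 (Relative entropy predictor).** For $a,b>0$, let $I(a,b)=a\log(a/b)-a+b$ be the relative entropy of $\mathrm{Poi}(a)$ with respect to $\mathrm{Poi}(b)$. For $L>0$, set
$$\rho(d,L)=\max\{b>0:\ I(d,b)\le L\}.$$

The function $I(d,\cdot)$ increases continuously from $0$ to $\infty$ on $[d,\infty)$, and $\rho(d,\cdot)$ is its inverse. We will also use the Chernoff bound $\Pr(\mathrm{Poi}(t)\le a)\le e^{-I(a,t)}$ for $0<a<t$.

**Proposition 1 (Dual representation of $\rho$).** *Let $\rho=\rho(d,L)$. Then:*

1. *$\rho=\min_{0<\theta<1}\,\theta^{-1}\big(L-d\log(1-\theta)\big)$, with the minimum attained at $\theta=1-d/\rho$.*
2. *$d+L\le\rho\le d+\sqrt{2dL}+L$.*
3. *If $L\ge\log2$, then $\rho(d,L+\log 2)\le\rho(d+2,L+\log2)\le\rho+6\sqrt\rho$.*

*Proof.* See Appendix A. $\square$

The dual representation tells us what to aim for: a bound of $(1-\theta)^{-d}$ on the expectation of $\exp(\theta n\,c(\hat h,\mathbb P))$. We reduce this to a statement about finite sets.

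**Definition 4 (Error weight).** Let $S\mapsto h_S$ be a randomized map from realizable sets to classifiers, such that $h_S$ always labels $S$ correctly. It has *error weight at most $Z$ at $\theta\in(0,1)$* if every realizable set $U$ satisfies
$$\sum_{E\subseteq U}\theta^{|E|}\,\Pr\big(h_{U\setminus E}\text{ mislabels every }z\in E\big)\le Z.\tag{3}$$

Counting subsamples by their number of violations is familiar from Clarkson and Shor (1989). The next proof combines such a count with the classical ghost sample argument.

**Theorem 2 (Exponential moment bound).** *Suppose that $S\mapsto h_S$ has error weight at most $Z$ at $\theta$. Let $S^{(k)}$ be the set of distinct values among the first $k$ of a sequence of independent examples from a model $\mathbb P$. Let $N\sim\mathrm{Poi}(t)$ be independent of everything else. Then*
$$\mathbb E\exp\big(\theta t\,c(h_{S^{(N)}},\mathbb P)\big)\le Z.$$

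*Proof.* Put $a_{k,j}=\mathbb E[c(h_{S^{(k)}},\mathbb P)^j]$. This is the probability that the classifier trained on $k$ examples mislabels $j$ further independent examples.

Condition on $\nu$ examples $z_1,\dots,z_\nu$, and let $U$ be the set of their values. For $J\subseteq\{1,\dots,\nu\}$, let $\pi_J$ be the conditional probability that the classifier trained on $\{z_i:i\notin J\}$ mislabels every $z_i$ with $i\in J$.

If $\pi_J>0$, no value occurs both inside and outside $J$, because training examples are labeled correctly. Then $E=\{z_i:i\in J\}$ determines $J$, the training set is $U\setminus E$, and $|J|\ge|E|$. Hence (3) gives $\sum_J\theta^{|J|}\pi_J\le Z$. Taking expectations and using exchangeability, we get
$$\sum_{j=0}^\nu\binom\nu j\theta^ja_{\nu-j,j}\le Z.$$
The expectation in the theorem therefore equals
$$\sum_{k,j\ge0}e^{-t}\frac{t^k}{k!}\frac{(\theta t)^j}{j!}a_{k,j}=\sum_{\nu\ge0}e^{-t}\frac{t^\nu}{\nu!}\sum_{j=0}^\nu\binom\nu j\theta^ja_{\nu-j,j}\le Z.\qquad\square$$

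## 4. Peeling learners are optimal

### 4.1. Peeling learners

Fix a leave-one-out rule $B$ of order $d$ and a number $\theta\in(0,1)$. Call a time in $[0,1-\theta]$ *early* and a time in $(1-\theta,1]$ *late*.

A *schedule* for a realizable set $S$ is a vector $\tau\in[0,1]^S$. Given a schedule, write $S[\sigma]=\{z\in S:\tau_z<\sigma\}$. The schedule is *clean* if its coordinates are distinct and $B(S[\tau_z])$ labels $z$ correctly whenever $\tau_z$ is late.

**Definition 5 (Peeling).** Given a realizable set $S$ of size $s$, draw a schedule as follows.

1. If $s\le d$, set $m=s$. Otherwise draw $m=d+\mathrm{Bin}(s-d,1-\theta)$.
2. Set $S_s=S$. For $j=s,s-1,\dots,m+1$, draw $z_j$ uniformly among the $z\in S_j$ that $B(S_j\setminus\{z\})$ labels correctly, and set $S_{j-1}=S_j\setminus\{z_j\}$.
3. Give the elements of $S_m$ independent uniform early times. Draw $s-m$ independent uniform late times, and assign them in increasing order to $z_{m+1},\dots,z_s$.

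By Definition 1, step 2 always has at least $j-d\ge1$ candidates.

**Lemma 1 (Change of measure).** *The peeling schedule is almost surely clean, and its density on $[0,1]^S$ is at most $(1-\theta)^{-d}$.*

*Proof.* It is clean because $S[\tau_{z_j}]=S_{j-1}$ almost surely. If $s\le d$, the density is at most $(1-\theta)^{-s}\le(1-\theta)^{-d}$.

Let $s>d$. A schedule determines $m$ and $z_{m+1},\dots,z_s$. Multiplying the contributions of the three steps bounds its density by
$$\binom{s-d}{m-d}(1-\theta)^{m-d}\theta^{s-m}\cdot\frac{(m-d)!}{(s-d)!}\cdot\frac{(s-m)!}{(1-\theta)^m\theta^{s-m}}=(1-\theta)^{-d}.\qquad\square$$

**Definition 6 (Peeling classifier and learner).** Given $S$, draw a peeling schedule. For each instance $x$ not appearing in $S$, draw an independent uniform late time $\sigma_x$ and set
$$h_S(x)=B(S[\sigma_x])(x).$$
On instances appearing in $S$, let $h_S$ return the observed label.

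The *peeling learner* with parameters $\theta$ and $t\in(0,n]$ draws $N\sim\mathrm{Poi}(t)$ conditioned on $N\le n$, and outputs $\hat h=h_{S^{(N)}}$.

Once the times are drawn, $\hat h$ is an ordinary $\{0,1\}$-valued classifier. Peeling takes at most $n^2$ evaluations of $B$, and each prediction takes one more.

**Proposition 2 (Error weight of peeling).** *The peeling classifier has error weight at most $(1-\theta)^{-d}$ at $\theta$.*

*Proof.* Fix a realizable set $U$. For $E\subseteq U$, let $\Omega_E$ consist of all $\tau\in[0,1]^U$ with distinct coordinates such that, for every $z\in U$,
$$z\in E\iff\tau_z\text{ is late and }B\big(\{z'\in U\setminus E:\tau_{z'}<\tau_z\}\big)\text{ mislabels }z.\tag{4}$$

The sets $\Omega_E$ are disjoint. Indeed, suppose that $\tau\in\Omega_E\cap\Omega_{E'}$ with $E\ne E'$, and let $z$ be the earliest element of the symmetric difference. The right side of (4) at $z$ is then the same for $E$ and $E'$, while the left side is not.

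Now run the construction of $h_{U\setminus E}$, and extend its schedule to $U$ by setting $\tau_z=\sigma_x$ for $z=(x,y)\in E$. Distinct elements of $U$ have distinct instances. By Lemma 1, the extended vector thus has density at most $(1-\theta)^{-d}\theta^{-|E|}$.

If $h_{U\setminus E}$ mislabels all of $E$, this vector lies in $\Omega_E$ almost surely. For $z\in E$, condition (4) holds by the definition of the classifier. For $z\notin E$, it holds because the schedule is clean. The left side of (3) is therefore at most
$$(1-\theta)^{-d}\sum_{E\subseteq U}\operatorname{vol}(\Omega_E)\le(1-\theta)^{-d}.\qquad\square$$

**Theorem 3 (Feasibility of peeling).** *Under every model, the peeling learner satisfies*
$$\mathbb E\exp\big(\theta t\,c(\hat h,\mathbb P)\big)\le\frac{(1-\theta)^{-d}}{\Pr(\mathrm{Poi}(t)\le n)}.\tag{5}$$
*If $n\varepsilon>d$, the choices $t=n$ and $\theta=1-d/(n\varepsilon)$ give*
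$$\Pr\big(c(\hat h,\mathbb P)>\varepsilon\big)\le2e^{-I(d,n\varepsilon)}=2\Big(\frac{en\varepsilon}{d}\Big)^de^{-n\varepsilon}.\tag{6}$$
*Consequently, $M(d,\varepsilon,\delta)\le\lceil\rho(d,\log(2/\delta))/\varepsilon\rceil$ for all $d$, $\varepsilon$ and $\delta$.*

*Proof.* Theorem 2 and Proposition 2 give the bound $(1-\theta)^{-d}$ when $N$ is unconditioned. Conditioning on $N\le n$ yields (5).

For integer $n$ we have $\Pr(\mathrm{Poi}(n)\le n)\ge1/2$ (Teicher 1955). With $t=n$, Markov's inequality bounds the disappointment by $2(1-\theta)^{-d}e^{-\theta n\varepsilon}$, which is (6) for the stated $\theta$. Finally, $n\varepsilon\ge\rho(d,\log(2/\delta))$ implies $n\varepsilon>d$ and $I(d,n\varepsilon)\ge\log(2/\delta)$. $\square$

**Remark 1 (No tuning).** Take $\theta=1/2$ and $t=n$. By (5), this single learner has risk at most $(1.39\,d+2\log(2/\delta))/n$ with probability at least $1-\delta$, for every $\delta$.

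**Remark 2 (Other label spaces).** The proofs use only Definition 1. Leave-one-out rules of order $d$ exist for partial classes of VC dimension $d$ (Aden-Ali et al. 2023b) and for multiclass classes of DS dimension $d$ (Pabbaraju 2026). Theorem 3 therefore holds unchanged in both settings. The lower bounds below carry over as well, since binary classes are special cases.

### 4.2. Optimality among all learners

The next lemma shows that on suitable classes no learner can make $n\,c(\hat h,\mathbb P)$ noticeably smaller than a sum of $d$ exponential variables. It uses paths in trees, an idea we take from the lower bound of Li et al. (2001) on the expected risk. Here we need the whole upper tail.

**Lemma 2 (Hard classes).** *Fix $\lambda>0$, $\beta\in(0,1)$ and an integer $D\ge1$, and put $\kappa=\lambda D$. There is a constant $A=A(\lambda,\beta,D)$ and, for each $d$, a class of VC dimension at most $d$ on a finite space with the following property. For all $t\ge Ad$ and $b>0$, and every learner using $n$ examples, some model satisfies*
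$$\Pr\big(t\,c(\hat h,\mathbb P)>b-2\lambda d\big)\ge(1-\beta)\Pr\Big(\sum_{i=1}^d\min(W_i,\kappa)\ge b\Big)-\Pr(\mathrm{Poi}(t)<n).$$

*Proof.* See Appendix A. $\square$

**Theorem 4 (Optimality of peeling).** *Along every sequence of triples $(d,\varepsilon,\delta)$ with $\delta\le1/2$, $\varepsilon\to0$ and $d+\log(1/\delta)\to\infty$,*
$$M(d,\varepsilon,\delta)=(1+o(1))\,\frac{\rho(d,\log(1/\delta))}{\varepsilon}.$$

*Proof.* Write $L=\log(1/\delta)$ and $\rho=\rho(d,L)$. Theorem 3 and Proposition 1 give $\varepsilon M\le\rho+6\sqrt\rho+\varepsilon$, and $\rho\ge d+L\to\infty$. This proves the upper bound.

Suppose the lower bound fails. Pass to a subsequence on which $\varepsilon M/\rho$ converges to a limit below one and $L/d\to\ell\in[0,\infty]$.

*Case 1: $\ell=\infty$.* Then $L\to\infty$ and $\rho/L\to1$. We use the argument of Blumer et al. (1989). Take two instances and two functions that differ only at one of them, and give that instance mass $\varepsilon'=\varepsilon(1+\varepsilon)$. If it is not sampled, then under one of the two functions the learner mislabels it with probability at least $1/2$. Hence $\delta\ge\frac12(1-\varepsilon')^M$. This gives $\varepsilon M\ge(1-o(1))L$, a contradiction.

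*Case 2: $\ell<\infty$.* Then $d\to\infty$ and $\rho/d\to u$, where $u\ge1$ solves $I(1,u)=\ell$. There is $v\in(0,u)$ such that eventually $n=\lfloor vd/\varepsilon\rfloor$ examples suffice for every class. Choose $v<v'<w<u$, and set
$$\lambda=\frac{w-v'}2,\qquad t=\frac{v'd}\varepsilon,\qquad b=wd,\qquad\beta=\frac14.$$
Then $b-2\lambda d=t\varepsilon$. For any fixed $D$, the condition $t\ge Ad$ holds eventually. Also,
$$\Pr(\mathrm{Poi}(t)<n)\le e^{-(d/\varepsilon)I(v,v')}=o(\delta),$$
because $L=O(d)$. Lemma 2 now gives, for every fixed $D$,
$$(1+o(1))\,\delta\ge\frac34\Pr\Big(\sum_{i=1}^d\min(W_i,\kappa)\ge wd\Big).\tag{7}$$

If $w<1$, choose $D$ with $\mathbb E\min(W_1,\kappa)>w$. The right side of (7) tends to $3/4$, which contradicts $\delta\le1/2$.

If $w\ge1$, choose $w'\in(w,u)$ and $\eta>0$ with $I(1,w')+\eta<\ell$. Let $\mathbb Q$ make the $W_i$ independent and exponential with mean $w'$, and choose $D$ with $\mathbb E_{\mathbb Q}\min(W_1,\kappa)>w$. The log-likelihood ratio of one coordinate under $\mathbb Q$ against the original law has $\mathbb Q$-mean $w'-1-\log w'=I(1,w')$.

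By the law of large numbers, with $\mathbb Q$-probability tending to one, the event in (7) occurs and the total log-likelihood ratio is at most $d(I(1,w')+\eta)$. The probability in (7) is therefore at least $(1-o(1))e^{-d(I(1,w')+\eta)}$. This contradicts (7), since $\delta=e^{-d(\ell+o(1))}$. $\square$

Thus $\varepsilon M\sim d$ when $L=o(d)$, and $\varepsilon M\sim L$ when $d=o(L)$. In between, the two contributions do not simply add. For instance, $L=d$ gives $\varepsilon M/d\to3.146\ldots$

**Theorem 5 (Fixed dimension and confidence).** *Fix $d$ and $\delta\in(0,1)$, and define $q(d,\delta)$ by $\Pr(W_1+\dots+W_d>q(d,\delta))=\delta$. Then*
$$q(d,\delta)\le\liminf_{\varepsilon\to0}\varepsilon M(d,\varepsilon,\delta)\le\limsup_{\varepsilon\to0}\varepsilon M(d,\varepsilon,\delta)\le\rho(d,\log(1/\delta)).$$

*Proof.* For the upper bound, fix $\eta>0$ and put $\rho'=\rho(d,\log(1/\delta)+\eta)$. Take $t=\rho'/\varepsilon$, $n=\lceil(1+\eta)t\rceil$ and $\theta=1-d/\rho'$. For small $\varepsilon$ we have $\Pr(\mathrm{Poi}(t)\le n)\ge e^{-\eta}$. Then (5) bounds the disappointment by $e^{\eta-I(d,\rho')}=\delta$. Now let $\eta\to0$.

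For the lower bound, suppose that $n=\lfloor v/\varepsilon\rfloor$ examples suffice along a sequence $\varepsilon\to0$, where $0<v<q(d,\delta)$. Choose $v<v'<b<q(d,\delta)$. Apply Lemma 2 with $\lambda=(b-v')/(2d)$, $t=v'/\varepsilon$ and $D$ so large that $\kappa\ge b$. Truncation at $\kappa$ then does not affect the event, and $\Pr(\mathrm{Poi}(t)<n)\to0$. We obtain $\delta\ge(1-\beta)\Pr(W_1+\dots+W_d\ge b)$, which is false for small $\beta$. $\square$

**Remark 3 (The middle term).** For fixed $\delta$ and $d\to\infty$, the central limit theorem gives $q(d,\delta)=d+(z_\delta+o(1))\sqrt d$, where $z_\delta$ is the upper standard normal $\delta$-quantile. Since $z_\delta\sim\sqrt{2\log(1/\delta)}$ as $\delta\to0$, the coefficient of $\sqrt{2d\log(2/\delta)}$ in our explicit bound cannot be lowered either.

## 5. Extension to continuous instance spaces and bounded costs

All proofs for this section are in Appendix A. As is customary in learning theory, we assume that the rule $B$ is jointly measurable in the sample and the test point.

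On an uncountable space, independent times for all instances do not define a measurable classifier. We therefore draw one time per cell of a finite partition. Suppose that $\mathcal X$ has finite measurable partitions $\Pi_0,\Pi_1,\dots$, each refining the previous one, such that any two points are eventually separated. Every separable metric space has such a sequence.

Given $S$, let $k(S)$ be the least $k$ for which the instances of $S$ lie in different cells of $\Pi_k$. Draw a peeling schedule $\tau$. If a cell $C\in\Pi_{k(S)}$ contains the instance of some $z\in S$, set $\sigma_C=\tau_z$. Otherwise draw an independent uniform late time $\sigma_C$. Let $h_S$ return the observed labels on $S$, and set $h_S(x)=B(S[\sigma_C])(x)$ for all other $x\in C$. This classifier is measurable.

**Theorem 6 (Feasibility and optimality revisited).** *This classifier has error weight at most $(1-\theta)^{-(d+2)}$ at $\theta$. Hence Theorem 3 holds on such spaces with $d+2$ in place of $d$ in the bounds and in the choice of $\theta$. Theorem 4 holds unchanged.*

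We turn to general stochastic programs. A decision $a$ incurs a measurable cost $\gamma(a,\xi)\in[0,1]$, where $\xi$ ranges over any measurable space, and $c(a,\mathbb P)=\mathbb E_{\mathbb P}\gamma(a,\xi)$. The cost of a finite mixture of decisions is their average cost. If the problem is convex, the barycenter of a mixture costs no more than the mixture.

Suppose that a permutation-invariant rule $B$ satisfies, almost surely under each model in a given family,
$$\sum_{i=1}^j\gamma\big(B((\xi_l)_{l\le j,\,l\ne i}),\xi_i\big)\le d\qquad\text{for all }j\le n.\tag{8}$$
Let $\mathrm{kl}(p,q)$ be the relative entropy of a Bernoulli law with mean $p$ with respect to one with mean $q$.

**Theorem 7 (Finite sample guarantee for bounded costs).** *Assume (8), and let $d/n<\varepsilon<1$. There is a deterministic procedure that maps $n$ samples to a mixture $\hat a$ such that, under each model in the family,*
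$$\Pr\big(c(\hat a,\mathbb P)>\varepsilon\big)\le e^{-n\,\mathrm{kl}(d/n,\,\varepsilon)}.$$

For $d<n$ and $r>0$, take $\varepsilon=\max\{q:\mathrm{kl}(d/n,q)\le r\}$. This is the distributionally robust predictor of Van Parys et al. (2017) for a $\{0,1\}$-valued cost with empirical mean $d/n$. Theorem 7 meets it with disappointment at most $e^{-rn}$, with no factor depending on the size of the state space.

**Remark 4 (A deterministic learner).** A leave-one-out rule of order $d$ satisfies (8) once it is made to return observed labels. The weighted majority vote of $\hat a$ has risk at most $2c(\hat a,\mathbb P)$. Moreover, $n\,\mathrm{kl}(d/n,\varepsilon)=I(d,n\varepsilon)+I(n-d,n-n\varepsilon)\ge I(d,n\varepsilon)$. A deterministic learner therefore achieves risk at most $2\rho(d,\log(1/\delta))/n$ with probability at least $1-\delta$. This also improves on (1).

**Proposition 3 (Optimality for bounded costs).** *Let $d\le n$, $\varepsilon\in(0,1)$ and $\eta>0$. There is a problem satisfying (8) on which every procedure has, under some model, disappointment at least $\Pr(\mathrm{Bin}(n,\varepsilon)<d)-\eta$.*

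If $d/n\to p\in(0,\varepsilon)$, this binomial probability equals $e^{-n\,\mathrm{kl}(p,\varepsilon)+o(n)}$ by Sanov's theorem. The exponent in Theorem 7 is thus exact even for fixed $\varepsilon$.

## Appendix A. Proofs

**Proof of Proposition 1.** For $b>d$, the maximum of $\theta b+d\log(1-\theta)$ over $\theta\in(0,1)$ equals $I(d,b)$ and is attained at $\theta=1-d/b$. Taking $b=\rho$ proves assertion 1.

The lower bound in assertion 2 follows from assertion 1 and $-\log(1-\theta)\ge\theta$. For the upper bound, put $s=\sqrt{2L/d}$ and $b=d(1+s+s^2/2)$. As $\log(1+s+s^2/2)\le s$, we have $I(d,b)\ge ds^2/2=L$, so $\rho\le b$.

Assertion 1 shows that $\rho$ increases with $d$, which gives the first inequality in assertion 3. With $\theta=1-d/\rho$, it also gives
$$\rho(d+2,L+\log2)\le\rho+\frac{\log2+2\log(\rho/d)}\theta.$$
Since $L=I(d,\rho)\le(\rho-d)^2/(2d)$ and $2L\ge1$, we have $1/\theta=1+d/(\rho-d)\le1+\sqrt d\le2\sqrt\rho$. Writing $u=\rho/d$, we also have
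$$\frac{\log u}\theta=\log u+\frac{\log u}{u-1}\le\log\rho+1\le2\sqrt\rho.$$
The increment is thus at most $(2\log2+4)\sqrt\rho\le6\sqrt\rho$. $\square$

**Proof of Lemma 2.** *The class.* Fix an integer $K\ge2De^\kappa/\beta$, and set $A=\lambda(K+K^2+\dots+K^D)$. Take $d$ disjoint complete $K$-ary trees of depth $D$. The instances are their non-root nodes and one further point $*$. A member of the class chooses one root-to-leaf path in each tree and labels exactly the non-root nodes of these paths by $1$.

No two nodes of the same tree are shattered. If they are comparable, the descendant cannot be labeled $1$ while the ancestor is labeled $0$. If they are incomparable, they cannot both be labeled $1$. The label of $*$ is always $0$. The VC dimension is therefore at most $d$.

Give each node mass $\lambda/t$ and put the remaining mass on $*$, which is possible since $t\ge Ad$. Draw the $d$ paths independently and uniformly. It suffices to prove the inequality on average over the paths.

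*Poisson sampling.* Let a second learner receive $N\sim\mathrm{Poi}(t)$ examples. It runs the given learner on the first $n$ if $N\ge n$, and outputs the zero classifier otherwise. Call its output $g$. We can couple the learners so that $g=\hat h$ unless $N<n$, which accounts for the last term in the lemma.

The numbers of visits to the nodes are now independent $\mathrm{Poi}(\lambda)$ variables, independent of the paths. Given the counts, the order of the sample is uniform. We may thus view $g$ as a function of the counts, the labels of visited points and an independent seed.

*Unvisited tails.* Let $T_i$ be the longest terminal segment of the $D$ non-root nodes of path $i$ that contains no visited node, and put $G_i=|T_i|$. The $G_i$ are independent, with $\Pr(G_i\ge j)=e^{-\lambda j}$ for $0\le j\le D$. So $G_i$ has the law of $\min(\lfloor W_i/\lambda\rfloor,D)$, and
$$\Pr\Big(\lambda\sum_iG_i\ge b-\lambda d\Big)\ge\Pr\Big(\sum_i\min(W_i,\kappa)\ge b\Big).\tag{9}$$

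Let $H_i$ be the set of nodes of tree $i$ that $g$ labels $1$, and put $Y_i=|H_i\cap T_i|\,\mathbf 1\{|H_i|\le2D\}$. Then $g$ mislabels at least $G_i-Y_i$ nodes of tree $i$. This is clear if $|H_i|\le2D$. Otherwise $g$ has more than $D\ge G_i$ false positives in that tree. Hence
$$t\,c(g,\mathbb P)\ge\lambda\sum_i(G_i-Y_i).\tag{10}$$

*The tails cannot be guessed.* We claim that $\mathbb E[Y_i\mid G_1,\dots,G_d]\le\beta$. Condition in addition on the seed, the count at $*$, the paths and counts in the other trees, and the part of path $i$ above $T_i$ together with its counts. Let $\omega$ be the vector of counts at all remaining nodes of tree $i$.

Every visited node among these has label $0$. So $H_i$ is a function of $\omega$ alone, which we extend arbitrarily to values of $\omega$ that cannot occur. The segment $T_i$ is uniform among the $K^{G_i}$ continuations of the upper part. Given $T_i$, the coordinates of $\omega$ are independent $\mathrm{Poi}(\lambda)$ variables conditioned to vanish on $T_i$.

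Compare this with the law under which $T_i$ is uniform and $\omega$ is unconditioned and independent of $T_i$. The true law has density at most $e^{\lambda G_i}\le e^\kappa$ with respect to it. Under the comparison law, each node lies in $T_i$ with probability at most $1/K$, whatever $\omega$ is. The conditional expectation of $Y_i$ is thus at most $2De^\kappa/K\le\beta$, as claimed.

By Markov's inequality, $\sum_iY_i<d$ with probability at least $1-\beta$ given $G_1,\dots,G_d$. Combining this with (9) and (10) proves the lemma. $\square$

**Proof of Theorem 6.** Fix a realizable set $U$. The partitions that $\Pi_0,\Pi_1,\dots$ induce on $U$ form a chain under refinement, so different ones have different numbers of blocks. Fix one of them, $\mathcal Q$, and put
$$j=|U|-|\mathcal Q|=\sum_{C\in\mathcal Q}(|C|-1).$$
We bound the contribution to (3) of the sets $E$ for which $\Pi_{k(U\setminus E)}$ induces $\mathcal Q$.

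For such an $E$, each block contains at most one element of $S=U\setminus E$. If $l$ blocks contain none, then $|E|=j+l$. By Lemma 1, the vector $\sigma\in[0,1]^{\mathcal Q}$ of block times has density at most $(1-\theta)^{-d}\theta^{-l}$.

Let $\Omega_E$ be the set of $\sigma$ with distinct coordinates such that:

- (a) each block with an early time contains exactly one element of $S$;
- (b) in each block $C$ with a late time, the elements of $S$ are exactly those labeled correctly by $B\big(S\cap\bigcup_{C':\,\sigma_{C'}<\sigma_C}C'\big)$.

If $h_S$ mislabels all of $E$, then $\sigma\in\Omega_E$ almost surely. Condition (a) holds because blocks without an element of $S$ receive late times. Condition (b) holds for elements of $S$ because the schedule is clean, and for elements of $E$ by the definition of $h_S$. The term of $E$ in (3) is therefore at most $(1-\theta)^{-d}\theta^j\operatorname{vol}(\Omega_E)$.

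Now fix $\sigma$. Once one element has been chosen in each early block, condition (b) determines $S$ in the late blocks, one after another in order of time. So $\sigma$ lies in at most $\prod_{C:\,\sigma_C\text{ early}}|C|$ of the sets $\Omega_E$. Integrating over $\sigma$ and using Bernoulli's inequality, we find
$$\sum_E\operatorname{vol}(\Omega_E)\le\prod_{C\in\mathcal Q}\big(1+(1-\theta)(|C|-1)\big)\le(2-\theta)^j.$$
Each value of $j$ arises from at most one $\mathcal Q$. The left side of (3) is thus at most
$$(1-\theta)^{-d}\sum_{j\ge0}\big(\theta(2-\theta)\big)^j=(1-\theta)^{-(d+2)}.$$

The proof of Theorem 2 does not use countability, so Theorem 3 follows with $d+2$. Assertion 3 of Proposition 1 shows that this change does not affect the upper bound in Theorem 4. The lower bound was proved on finite spaces and remains valid. $\square$

**Proof of Theorem 7.** Put $m=\lfloor d/\varepsilon\rfloor$ and $k=n-m\ge1$. Start from $R_n=\{1,\dots,n\}$. For $j=n,\dots,m+1$, choose $i_j\in R_j$ at random, giving the index $i$ probability proportional to $1-\gamma(B(\xi_{R_j\setminus\{i\}}),\xi_i)$. By (8), these weights sum to at least $j-d>0$. Set
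$$R_{j-1}=R_j\setminus\{i_j\},\qquad a_j=B(\xi_{R_{j-1}}),\qquad c_j=c(a_j,\mathbb P).$$

Let $\hat a$ be the conditional law of $a_J$ given the data, where $J$ is independent and uniform on $\{m+1,\dots,n\}$. This mixture is a deterministic function of the data. Jensen's inequality and the inequality of arithmetic and geometric means give
$$\mathbb E\,(1-c(\hat a,\mathbb P))^{-k}\le\mathbb E\prod_{j=m+1}^n(1-c_j)^{-1}.$$

There are $n!/m!$ possible sequences $(i_n,\dots,i_{m+1})$. A fixed one is selected with probability at most $\prod_j(1-\gamma(a_j,\xi_{i_j}))/(j-d)$. For this fixed sequence, $a_j$ does not depend on $\xi_{i_j},\dots,\xi_{i_n}$. Integrating out $\xi_{i_n},\dots,\xi_{i_{m+1}}$ in turn shows that
$$\mathbb E\prod_{j=m+1}^n\frac{1-\gamma(a_j,\xi_{i_j})}{1-c_j}\le1.$$
Here we read $0/0$ as $0$: if $c_j=1$, the numerator vanishes almost surely and the sequence is not selected. Summing over all sequences gives
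$$\mathbb E\,(1-c(\hat a,\mathbb P))^{-k}\le\prod_{j=m+1}^n\frac j{j-d}.$$

By Markov's inequality, the disappointment is at most $\exp\sum_{j=m+1}^n\phi(j)$, where $\phi(s)=\log\frac{1-\varepsilon}{1-d/s}$. The function $\phi$ is decreasing for $s>d$ and vanishes at $d/\varepsilon\in[m,m+1)$. It is the derivative of $-s\,\mathrm{kl}(d/s,\varepsilon)$, which also vanishes at $d/\varepsilon$. Therefore
$$\sum_{j=m+1}^n\phi(j)\le\int_{d/\varepsilon}^n\phi(s)\,\mathrm ds=-n\,\mathrm{kl}(d/n,\varepsilon).\qquad\square$$

**Proof of Proposition 3.** We use the secret sharing scheme of Shamir (1979). Take an integer $N\ge d$ and a prime $p>N$. A model is specified by polynomials $f_1,\dots,f_N$ of degree less than $d$ over $\mathbb F_p$. It generates
$$\xi=\big(j,\ f_j(0),\ (f_i(j))_{i<j}\big),\qquad j\text{ uniform on }\{1,\dots,N\}.$$
A decision is a vector $a\in\mathbb F_p^N$, with cost $\mathbf 1\{a_j\ne f_j(0)\}$.

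Let $B$ copy every observed value $f_j(0)$, and recover $f_i(0)$ by interpolation whenever $d$ distinct indices above $i$ have been sampled. A left-out sample can incur a cost only if its index is unrepeated and is among the $d$ largest distinct indices. So (8) holds.

Draw the polynomials independently and uniformly. Let $J$ be the $d$-th largest sampled index, counted with multiplicity. At least $N-J-d+1$ indices $i>J$ are unsampled. For each of them the sample reveals fewer than $d$ values of $f_i$, all at nonzero points, so $f_i(0)$ is uniform given the sample.

The number of these values that a procedure guesses correctly, averaged over its mixture, thus has expectation at most $N/p$. With probability at least $1-N/p$ it is less than one, and then $c(\hat a,\mathbb P)\ge(N-J-d)/N$.

Let $N\to\infty$ and $p/N\to\infty$. Then $1-J/N$ converges in law to the $d$-th smallest of $n$ independent uniform variables on $[0,1]$. This order statistic has a continuous law and exceeds $\varepsilon$ with probability $\Pr(\mathrm{Bin}(n,\varepsilon)<d)$. For large $N$ and $p/N$, the claimed bound therefore holds on average over the models, and hence for one of them. $\square$
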